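# A Subquadratic Dynamic Algorithm for Exact Densest Subgraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A $(1+\epsilon)$-approximate densest subgraph can be maintained under edge insertions and deletions in polylogarithmic update time, even in weighted hypergraphs. For the *exact* problem, no algorithm was known to be polynomially faster than recomputation, which takes $n^{2+o(1)}$ time on a dense graph.

We give a randomized fully dynamic algorithm that maintains an exact densest subgraph in $O(n^{2-\delta})$ amortized update time, for an absolute constant $\delta>0$. It allows small integer weights and works against an adaptive adversary.

The algorithm is guided by rational approximation of the optimal density. If the density is extremely close to a fraction with a small denominator, a few random augmentations of an integral flow expose the optimum. Otherwise, the arithmetic of the density forces the vertices into groups that every small cut nearly respects, and a minimum cut can be found without reading most of the graph.

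## 1 Introduction

Let $G=(V,E,w)$ be a graph on $n$ vertices with positive integer weights, and let $w(S)$ be the total weight of the edges inside $S\subseteq V$. The *density* of a nonempty set $S$ is $w(S)/|S|$, and $\rho^*$ denotes the maximum density. In the *dynamic exact densest subgraph* problem, each update inserts or deletes an edge. After each update we must report $\rho^*$ and a set attaining it.

**Theorem 1.1 (Informal).** *There is a constant $\delta>0$ and a randomized algorithm for the dynamic exact densest subgraph problem with $O(n^{2-\delta})$ amortized update time, for weights up to $n^\delta$.*

For comparison, Goldberg's reduction [Gol84] and almost-linear maximum flow [CKL+22] recompute the answer in $n^{2+o(1)}$ time. On dense graphs, our update time is polynomially smaller than the time needed to read the input.

### 1.1 Perspective

**Previous work.** Dynamic algorithms for this problem have been approximate. Bhattacharya et al. [BHNT15] obtained a $(4+\epsilon)$-approximation in polylogarithmic update time, and Sawlani and Wang [SW20] improved the ratio to $1+\epsilon$. Bera, Bhattacharya, Choudhari and Ghosh [BBCG22], whose paper is our starting point, extended this to weighted hypergraphs and asked for a better dependence on $\epsilon$. Faster algorithms followed [CCH+24, DDGW26]. These bounds are all polynomial in $1/\epsilon$, and exactness can require $\epsilon<1/n^2$. The exact baseline of [BBCG22] solves a linear program from scratch.

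Polynomial lower bounds for the exact problem are known under the OMv conjecture [HKNS15], and Ko [Ko26] gives unconditional lower bounds. They are far below $n^2$.

**Significance of our result.** Two obstacles stand in the way of subquadratic time.

First, the problem contains dynamic directed reachability (Observation 2.1). The subquadratic algorithms for reachability [San04, BNS19] use fast matrix multiplication, and combinatorial ones are ruled out by the combinatorial 4-clique hypothesis [JX22].

Second, the underlying flow problem is fractional. One update changes $\rho^*$, and with it all $n$ terminal capacities in Goldberg's network. After clearing denominators, this can amount to $n$ units of flow. So even a subquadratic algorithm for unit changes to a flow network does not suffice.

Our exponent $\delta=1/15000$ is not optimized, and the algorithm is not meant to be practical. The result concerns graphs; we do not treat hyperedges of higher rank.

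### 1.2 An Overview of Our Techniques

Fix a small power $N$ of $n$. By Dirichlet's theorem, there are integers $p$ and $1\le q\le N^5$ for which $\eta=q\rho^*-p$ satisfies $|\eta|\le N^{-5}$. The quantity $s=|\eta|n$ decides how we proceed.

**Step I: Large $s$.** Scale an optimal fractional orientation by $q$. Every vertex then has load $\eta$ modulo 1, once its slack is counted. We deduce that the vertices fall into $O(s)$ groups, of which a small cut can seriously split only a few. Hence there is a sparse subgraph whose small cuts miss only arcs entering those few groups.

We run a potential-reduction method on this subgraph and reveal missing arcs on demand. Artificial gates with a small cost detect the groups needed by short flows. For long flows, the dual solution orders the vertices, and we reveal arcs between vertices that are close in this order. The principle that a flow rarely uses arcs jumping far in a suitable order also underlies [BBST24].

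**Step II: Small $s$.** Here we maintain an integral flow for the fixed threshold $p/q$. We repeatedly solve the relaxation in which all residual arcs have infinite capacity, and carry out one random unit of its solution. The residual capacity of the optimal cut shrinks in expectation. Once it is zero, the relaxation is exact. Tracking one unknown optimum in this way is in the spirit of Clarkson [Cla95].

## 2 Preliminaries and Notations

We write $z_+=\max(z,0)$ and $z_-=(-z)_+$. The notation $\tilde O$ hides polylogarithmic factors, and *whp* means with probability $1-n^{-C}$ for any desired constant $C$. We assume that $n$ is large. For capacities $c$ on ordered pairs, $c^+(S)$ is the total capacity leaving $S$.

The *excess* of $S$ at threshold $\lambda$ is $\mathrm{ex}_\lambda(S)=w(S)-\lambda|S|$. Some set has positive excess if and only if $\lambda<\rho^*$.

An *orientation* gives each edge $uv$ nonnegative values with $x(u,v)+x(v,u)=w(uv)$. The *load* of $v$ is $\ell(v)=\sum_u x(v,u)$. Then
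$$\mathrm{ex}_\lambda(S)=\sum_{v\in S}(\ell(v)-\lambda)-x^+(S).\tag{1}$$
This remains true for $S\subseteq V$ if we add edges to a new vertex $t$ and count them in both $\ell$ and $x^+$. By the max-flow min-cut theorem, some orientation has all loads at most $\rho^*$.

**Observation 2.1.** *Dynamic $u$–$v$ reachability reduces to our problem with $O(n)$ vertices and unit weights.*

*Proof.* Split vertices so that there are no antiparallel arcs, and let $d$ be the resulting number of vertices. Add a clique on $2d+1$ vertices with an Eulerian orientation. Add arcs into the clique so that every out-degree is $d$, except for $d+1$ at $u$ and $d-1$ at $v$. By (1), the underlying graph has $\rho^*>d$ exactly when $u$ cannot reach $v$. An arc update costs two edge updates. ∎

We use the bound $\omega<2.372$ on the matrix multiplication exponent [VXXZ24] and the following two facts.

**Fact 2.2** ([CKL+22, BCP+23]). *A maximum flow and a minimum cut in a network with $m$ arcs and polynomially bounded integer capacities can be computed deterministically in $m^{1+o(1)}$ time.*

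**Fact 2.3** (Min-ratio cycle solver [CKL+24]). *There is $\alpha=n^{-o(1)}$, with $\alpha\le 1/10$, for which the following holds with $\zeta=\alpha/8$. Consider a graph of polynomial size with arc gradients $g_e$ and lengths $L_e>0$, where $|g_e|$, $L_e$ and $1/L_e$ are polynomially bounded. Write $\|z\|=\sum_eL_e|z_e|$. A deterministic data structure maintains a circulation $f$, initially zero, under insertions of arcs with zero flow and under* Step *operations. A* Step *does one of two things.*

- *It stalls, certifying that $g^\top z\ge-\|z\|/10$ for every circulation $z$.*
- *It adds to $f$ a circulation $z$ with $g^\top z=-\alpha\zeta$ and $\|z\|\le\zeta$, and reports the flow on some arcs. These arcs may then be given new gradients and lengths.*

*Between operations, the last reported value $\bar f_e$ (initially zero) satisfies $L_e|f_e-\bar f_e|\le\zeta$. The total time is $n^{o(1)}$ times the number of vertices, arcs and steps.*

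As in [CKL+24], numbers passed to the solver are kept to polylogarithmically many bits.

Section 3 derives the main theorem from two subroutines, which we construct in Sections 4 and 5.

## 3 Reduction to Two Cut Problems

The first subroutine works on a *partly hidden network*. This is a network on $V\cup\{o,t\}$, with source $o$ and sink $t$, whose capacities are polynomially bounded rationals with a common polynomially bounded denominator. We are given:

- a partition of $V$ into $O(s)$ *groups*, each of size at most $n/s$;
- a subnetwork $H$;
- a list of *hidden pairs* $(u,B)$, where $u\in V$ and $B$ is a group.

Every arc outside $H$ goes from $u$ into $B$ for some hidden pair $(u,B)$. The arcs of a pair can be listed in $O(|B|)$ time.

A *cut* is a set containing $o$ but not $t$. A group $B$ is *bad* for a cut $S$ if $B\not\subseteq S$ and some hidden pair $(u,B)$ has $u\in S$. Thus every arc outside $H$ that leaves $S$ enters a bad group.

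**Theorem 3.1.** *Let $n^{\Omega(1)}\le s\le n$ and $1\le\kappa\le s^{1/3}$, and let $H$ and the list have total size $m_0=O(n^2)$. Suppose that the maximum flow is at most a given $k$, and that every cut of capacity at most $2k$ in $H$ has at most $\kappa$ bad groups. Then a minimum cut of the whole network can be found in $(m_0+\kappa n^2s^{-1/3})\,n^{o(1)}$ time.*

**Theorem 3.2.** *Fix a fraction $p/q$ with $q\le n$, and a graph with weights at most $N\le n$. There is a data structure with initial cost $\tilde O(n^{2.685})$ and amortized update time $\tilde O(qNn^{1.99})$ that supports the following query. Given $\lambda\in n^{-2}\mathbb Z$ and a positive integer $k<n$ with*
$$n|q\lambda-p|+n|q\rho^*-p|\le k,$$
*it returns whp a maximizer of $\mathrm{ex}_\lambda$, in $\tilde O(k^4n^{1.99})$ amortized time.*

### 3.1 Grouping the Vertices

The next lemma turns arithmetic information into the groups that Theorem 3.1 needs.

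**Lemma 3.3.** *Let $0<\eta\le1/2$, and let $c\ge0$ be capacities on the two directions of the edges of a forest on $V\cup\{t\}$. Suppose that $c(u,v)+c(v,u)\in\mathbb Z$ on each edge, and that $\sum_uc(v,u)\equiv\eta\pmod1$ for each $v\in V$.*

*In $O(n)$ time, we can partition $V$ into $O(\eta n+1)$ groups of size at most $1/\eta$ with the following property. For all $S\subseteq V\cup\{t\}$ and $0<\epsilon\le1/2$, at most $c^+(S)/\epsilon$ groups $B$ satisfy both $B\not\subseteq S$ and $|B\cap S|\ge\epsilon/\eta$.*

*Proof.* Discard the edges with integral capacities. Root the tree containing $t$ at $t$, and the other trees arbitrarily. Let $r_v$ be the fractional part of $c(v,\mathrm{parent}(v))$, with $r_v=0$ at a root. For $v\in V$, there is an integer $a_v\ge0$ with
$$r_v+a_v=\eta+\sum_{u\text{ child of }v}r_u.\tag{2}$$
Summing over $V$ gives $\sum_va_v+\sum_{u\text{ child of }t}r_u=\eta n$.

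Let $h_v=1$ if $r_v>1/2$, and $h_v=0$ otherwise. Let $j_v$ be the sum of $h_u$ over the children $u$ of $v$. We direct the forest and put a flow on it.

- If $h_v=0$, send $r_v$ from the parent to $v$.
- If $h_v=1$, send $1-r_v$ from $v$ to the parent.

Each resulting arc has flow at most $1/2$ and capacity at least $1/2$. The capacity of its reverse is at least its flow.

By (2), the net inflow at $v\in V$ is $\eta-m_v$, where $m_v=a_v+h_v-j_v$. Equation (2) also gives $j_v/2<a_v+(1+h_v)/2$. Hence $j_v\le2a_v+h_v$, that is, $m_v\ge-a_v$. Since $\sum_vm_v=\sum_va_v+j_t$, we get
$$\sum_v(m_v)_+\le2\sum_va_v+j_t\le2\eta n.$$

Call a vertex a *center* if it is $t$, has $m_v\ge1$, or has in-degree at least two. Every vertex of in-degree zero is of one of the first two kinds. In a directed forest, the vertices of in-degree at least two are no more numerous than those of in-degree zero. So there are $O(\eta n+1)$ centers.

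Every other vertex $v$ has exactly one entering arc, and net inflow at least $\eta$. Let $T_v$ be the set reachable from $v$ without entering a center. By induction, the arc entering $v$ carries at least $\eta|T_v|$. In particular, $|T_v|\le1/(2\eta)$.

Make each center in $V$ a singleton group; such a group never satisfies both conditions. For each center, take the sets $T_v$ of its non-center out-neighbors and pack them greedily into groups of size at most $1/\eta$. All but one of these groups per center have size more than $1/(2\eta)$. This gives $O(\eta n+1)$ groups in total.

Suppose that $B$ satisfies both conditions.

- If the center of $B$ is in $S$, some forest arc with its head in $B$ leaves $S$. It has capacity at least $1/2\ge\epsilon$.
- Otherwise, consider the vertices $v\in B\cap S$ whose in-neighbor is outside $S$. Their sets $T_v$ cover $B\cap S$. The reverses of their entering arcs leave $S$ and have total capacity at least $\eta|B\cap S|\ge\epsilon$.

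Different groups are charged to different ordered pairs, which proves the bound. ∎

### 3.2 The Fully Dynamic Algorithm

Let $N=\lceil n^{1/14000}\rceil$, and suppose that all weights are at most $N$.

**Preprocessing.** Divide the updates into *epochs* of length $\lceil n^{0.7}\rceil$. If an epoch begins with fewer than $2n^2/N$ edges, recompute the answer after each of its updates. This costs $n^{2+o(1)}/N$ per update.

Otherwise, $\rho^*\ge n/N$ throughout the epoch. Since $w(S)\le N|S|^2/2$, every densest set has at least $n/N^2$ vertices. Therefore one update changes $\rho^*$ by at most $N^3/n$. At the start of such an epoch, take the fraction nearest to $\rho^*$ with denominator at most $N^5$. Run the structure of Theorem 3.2 for this fraction throughout the epoch.

Divide the epoch into *phases* of $N$ updates. Let $\rho_0$ be the density at the start of a phase. Choose $p$ and $1\le q\le N^5$ minimizing $|q\rho_0-p|$, with $q$ smallest. Put $\eta=q\rho_0-p$ and $s=|\eta|n$. Dirichlet's theorem gives $s\le n/N^5$.

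*Case 1: $s<N^{33}$.* Then $p/q$ is within $N^{33}/n+O(N^3n^{-0.3})=o(N^{-10})$ of the density at the start of the epoch. Distinct fractions with denominators at most $N^5$ differ by at least $N^{-10}$. So $p/q$ is the fraction we already maintain, and the phase needs no preprocessing.

*Case 2: $s\ge N^{33}$.* Compute an orientation with loads at most $\rho_0$. Join each vertex to a new vertex $t$ by an edge of weight $\lceil\rho_0\rceil$, oriented so that every load in $V$ is exactly $\rho_0$. Cancel cycles of non-integral edges until these edges form a forest $F$. This preserves the loads and takes $\tilde O(n^2)$ time with dynamic trees [ST83]. Call the resulting orientation $x_0$.

Suppose first that $\eta>0$. Apply Lemma 3.3 to the capacities $qx_0$ on $F$, and set $k=4N^4$. For each vertex $u$ and group $B$, consider the arcs of positive capacity from $u$ into $B$ that are not on $F$. *Keep* $\lceil1/(N\eta)\rceil+3k$ of them, or all of them if there are fewer. If any are left over, declare $(u,B)$ hidden.

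**Update processing.** Record the update and pass it to the epoch's structure. Throughout the phase, $|\rho^*-\rho_0|\le N^4/n$.

Binary search over the multiples of $n^{-2}$ within $2N^4/n$ of $\rho_0$ for the largest $\lambda$ with positive maximum excess. A maximizer of $\mathrm{ex}_\lambda$ then has density greater than $\lambda\ge\rho^*-n^{-2}$. Distinct densities differ by at least $n^{-2}$, so this set is densest. It remains to answer $O(\log n)$ excess queries.

**Query processing.** In Case 1, use Theorem 3.2 with $k=3N^{33}$.

In Case 2, let $x$ agree with $x_0$ on the edges not updated in this phase. Orient the other present edges arbitrarily, and put $b(v)=\ell(v)-\lambda$. Form a network from the arcs of $x$ with tails in $V$, the arcs $(o,v)$ of capacity $b(v)_+$, and the arcs $(v,t)$ of capacity $b(v)_-$. By (1), the cut $S\cup\{o\}$ has capacity
$$\sum_vb(v)_+-\mathrm{ex}_\lambda(S).$$
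Let $H$ consist of the arcs that are kept, lie on $F$, lie on an updated pair, or are incident to $o$ or $t$. Apply Theorem 3.1 with $\kappa=12N^{10}$.

**Correctness.** We check the hypotheses of Theorem 3.1. We have $\kappa\le N^{11}\le s^{1/3}$. The maximum flow is at most $\|b\|_1\le2N^2+2N^4\le k$.

Let $S$ be a cut of capacity at most $2k$ in $H$, and let $B$ be bad because of the pair $(u,B)$. Among the kept arcs of this pair, at most $N$ were updated and at most $2k$ others leave $S$. Hence $|B\cap S|\ge1/(N\eta)$.

The capacity leaving $S$ under $qx_0$ on $F$ is at most $q(2k+N^2)\le3qk$. By Lemma 3.3 with $\epsilon=1/N$, there are at most $3qkN\le\kappa$ bad groups.

If $\eta<0$, reverse all arcs, both in the preprocessing and in the network, and exchange the source and the sink. The reversed scaled loads are congruent to $|\eta|$ modulo 1. The same argument applies, because Lemma 3.3 allows $t\in S$.

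**Runtime.** Per update, starting an epoch costs $\tilde O(n^{1.985})$, and maintaining its structure costs $\tilde O(N^6n^{1.99})$. Starting a phase costs $n^{2+o(1)}/N$ per update.

A query in Case 1 costs $\tilde O(N^{132}n^{1.99})=O(n^2/N)$. In Case 2 we have
$$m_0=O\!\left(ns\Big(\frac1{N|\eta|}+k\Big)\right)=O(n^2/N),\qquad\kappa n^2s^{-1/3}=O(n^2/N).$$
So the amortized update time is $n^{2+o(1)}/N$, and we obtain our main result.

**Theorem 3.4 (Formal version of Theorem 1.1).** *Let $\delta=1/15000$. Consider an initially edgeless $n$-vertex graph undergoing polynomially many insertions and deletions of edges with integer weights in $[1,n^\delta]$. There is a randomized algorithm that, whp, reports the maximum density and a densest set after every update, and has amortized update time $O(n^{2-\delta})$. The updates may depend on earlier outputs.*

## 4 Minimum Cuts in Partly Hidden Networks

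We prove Theorem 3.1. To *reveal* a pair is to add its arcs to the *known* network, which starts as $H$.

**Lemma 4.1.** *Given $n^{-O(1)}\le\Delta\le k$, we can reveal pairs so that either the known maximum flow increases by at least $\Delta/8$, or we certify that it was within $\Delta$ of the true maximum flow. If the known network and the list initially have total size $m_1$, this takes $(m_1+\kappa n^2s^{-1/3})n^{o(1)}$ time and reveals at most $\kappa n^{2+o(1)}s^{-1/3}$ arcs.*

### 4.1 The Algorithm

Compute a maximum flow in the known network. Pass to the residual networks, and divide all capacities by $\Delta$. A cut of known residual capacity at most $1/2$ has capacity at most $k+\Delta/2\le2k$ in $H$. It therefore has at most $\kappa$ bad groups.

Set
$$\gamma=2s^{-2/3},\qquad\tau=\frac1{16\kappa},\qquad\mu=\frac1{30\log_2n},\qquad\sigma=\frac{22\kappa\gamma}\mu,\qquad D=\frac{5\sigma n}\mu.$$
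Note that $\sigma=o(1)$.

The *auxiliary network* contains the known residual arcs and a *return arc* $(t,o)$. For each group $B$, it also has two vertices $z_B,z'_B$ and the following arcs:

- a *gate* $(z_B,z'_B)$ of capacity $\tau$;
- an *entry arc* $(u,z_B)$ of capacity 1 for each hidden pair $(u,B)$;
- an *exit arc* $(z'_B,v)$ of capacity 1 for each $v\in B$.

Let $M=(m_1+\kappa n^2s^{-1/3})n^{o(1)}$ be an upper bound on the number of arcs, which we justify below. Put $\Lambda=100M$. Gates have cost $p_e=\gamma\Lambda/2$, and all other arcs have $p_e=0$.

Let $\beta=n^{-10}$ and $\theta(z)=1/(z_++\beta)$. Fix a polynomially bounded $C$ exceeding every capacity by at least 1. Let $\psi$ be the function on $\mathbb R$ with $\psi'=-\theta$ and $\psi(0)=\ln(C/\beta)$. We decrease the potential
$$\Phi(f)=-\Lambda f_{\rm ret}+\sum_{e\ne\rm ret}\big(\psi(f_e)+\psi(c_e-f_e)+p_ef_e\big)$$
over circulations $f$. To do so, run Fact 2.3 with $g_{\rm ret}=-\Lambda$, $L_{\rm ret}=\Lambda$, and
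$$g_e=\theta(c_e-\bar f_e)+p_e-\theta(\bar f_e),\qquad L_e=\theta(c_e-\bar f_e)+p_e+\theta(\bar f_e).$$

Call an unrevealed pair *near* if its entry arc has $\theta(\bar f_e)\le2\sigma\Lambda$. We maintain each group's list of near pairs as arcs are reported. Call Step repeatedly, subject to these rules.

1. If $\bar f_{\rm ret}\ge1/4$, stop with *success*.
2. If the gate of an unopened group $B$ has $\bar f_e\ge\tau/2$, *open* $B$ by revealing all its pairs.
3. If Step stalls, perform a *round*: for every unopened group with at most $D$ near pairs, reveal those pairs.
4. After $R=\Theta(s\gamma\log^2n)$ rounds, with a sufficiently large constant, stop with *failure*.

### 4.2 Analysis

**Approximate feasibility.** The function $1/\theta$ is 1-Lipschitz. During a step we have $L_e|f_e-\bar f_e|\le2\zeta$, so the true partial derivative of $\Phi$ is within $4\zeta L_e$ of $g_e$. A step that does not stall therefore changes $\Phi$ by at most $-\alpha\zeta+4\zeta^2=-\alpha\zeta/2$.

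Each arc contributes $O(\log n)$ to $\Phi$ when it is inserted. If $f_e$ is at distance $d_e$ from $[0,c_e]$, then its term is at least $d_e/(2\beta)$. Moreover, $f_{\rm ret}\le1/4+o(1)$ throughout. It follows that
$$-\Lambda\le\Phi\le O(M\log n),\qquad\xi:=\sum_ed_e\le n^{-6}.$$

**Runtime.** There are $O(\Lambda\log n/(\alpha\zeta))=Mn^{o(1)}$ steps that do not stall, and their norms sum to $O(\Lambda\log n/\alpha)$. Every gate has length at least $\gamma\Lambda/2$. So the total movement of flow on gates is at most $n^{o(1)}/\gamma$, and at most $\kappa n^{o(1)}/\gamma$ groups are opened.

Opening a group costs $O(n^2/s)$, and a round costs $O(s+nD)$. The time spent revealing pairs, and hence the number of revealed arcs, is at most
$$\frac{\kappa n^{2+o(1)}}{\gamma s}+O\big(R(s+nD)\big)\le\kappa n^{2+o(1)}s^{-1/3}.$$
This bound holds as long as there are at most $M$ arcs, and it does not depend on $M$. We can therefore choose $M$ of the stated size so that it is never exceeded. Fact 2.3 gives the claimed time.

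**Success.** Suppose that after success some cut $S$ still has known residual capacity less than $1/8$. Add $z_B$ to $S$ if some hidden pair $(u,B)$ has $u\in S$. Add $z'_B$ as well if, in addition, $B\subseteq S$.

No entry or exit arc leaves the enlarged set, and the only gates leaving it are those of bad groups. Thus $f_{\rm ret}\le1/8+\kappa\tau+\xi<1/4$, a contradiction. So the known maximum flow has increased by at least $\Delta/8$.

**Failure.** We first describe what a stall tells us. The numbers in the next lemma are used only in the analysis.

**Lemma 4.2.** *At a stall, there are real numbers $y_v$ and $y_B$, with $y_o=1$ and $y_t=0$, satisfying the following. Write $S_x=\{v\in V\cup\{o,t\}:y_v>x\}$.*

- *(a) The set $J_0$ of those $x\in(0,1)$ for which $S_x$ has known residual capacity at most $1/2$ has measure at least $0.4$.*
- *(b) If $B$ is unopened, then $y_v\ge y_B-\gamma$ for all $v\in B$, and $y_u\le y_B+\gamma$ for all hidden pairs $(u,B)$.*
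- *(c) A near pair $(u,B)$ has $y_u\ge y_B-3\sigma$. Any other unrevealed pair has $y_u\le y_B-1.5\sigma$.*

*Proof.* By linear programming duality, a stall gives potentials $\pi$ such that $\nabla_e:=\pi_u-\pi_v$ satisfies $|g_e-\nabla_e|\le L_e/10$ on each arc $e=(u,v)$. The return arc gives $P:=\pi_o-\pi_t\in[0.9\Lambda,1.1\Lambda]$. On every other arc,
$$-1.1\,\theta(\bar f_e)\le\nabla_e\le1.1\big(\theta(c_e-\bar f_e)+p_e\big)-0.9\,\theta(\bar f_e).\tag{3}$$
Set $y=(\pi-\pi_t)/P$ and $y_B=y_{z_B}$.

Replacing $\bar f_e$ by $f_e$ changes either value of $\theta$ by a factor $1\pm2\zeta$. Also, $z_+\theta(z)\le1$. For an arc that is not a gate, (3) therefore gives
$$c_e(\nabla_e)_+-f_e\nabla_e=(c_e-f_e)(\nabla_e)_++f_e(\nabla_e)_-\le3.$$
For a gate we have $-f_e\nabla_e\le3$. This follows in the same way if $f_e\ge0$. If $f_e<0$, it follows from $|f_e|\le\xi$ and $\nabla_e\le\Lambda$.

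Flow conservation gives $\sum_{e\ne\rm ret}f_e\nabla_e=Pf_{\rm ret}$. Summing over the known residual arcs,
$$\sum_{e=(u,v)}c_e(y_u-y_v)_+\le f_{\rm ret}+3M/P\le0.3.$$
The left side bounds the average known residual capacity of $S_x$. Markov's inequality proves (a).

By conservation, the flow on an entry or exit arc never exceeds $\tau+\xi$. Hence $\theta(c_e-\bar f_e)\le2$ on these arcs. On an unopened gate, $\theta(c_e-\bar f_e)\le2/\tau=o(\gamma\Lambda)$. Substitute these bounds in (3) and divide by $P$. This gives (b) and, with the definition of near pairs, (c). ∎

Suppose that the true residual network carries a flow of value 1, and fix an acyclic such flow $\varphi$. We show that failure is impossible.

Let $\varphi_B$ be the total flow of $\varphi$ on currently unknown arcs into $B$. This quantity never increases. It is at most $n$, because at most one unit passes through each vertex.

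**Lemma 4.3.** *In every round, at least $\mu/(2\gamma)$ groups with $\varphi_B\ge1/(2\kappa)$ have $\varphi_B$ reduced by at least half.*

*Proof.* Take $y$ and $J_0$ from Lemma 4.2. For $x\in J_0$, at least $1/2$ unit of $\varphi$ leaves $S_x$ on unknown arcs. These arcs enter at most $\kappa$ bad groups.

Let $B(x)$ be a bad group with the largest $\varphi_B$ before the round. Then $\varphi_{B(x)}\ge1/(2\kappa)$, so $B(x)$ is unopened. Part (b) gives $|x-y_{B(x)}|\le\gamma$. In particular, any one group serves as $B(x)$ on a set of measure at most $2\gamma$.

The net flow out of $S_x$ is 1, and known arcs carry at most $1/2$ out of it. Hence
$$\varphi(\text{arcs entering }S_x)\le\kappa\,\varphi_{B(x)}.\tag{4}$$

The values $\varphi_{B(x)}$ lie in at most $3\log_2n$ dyadic ranges. So there are an integer $j$ and a set $J\subseteq J_0$ of measure at least $3\mu$ on which $2^{j-1}<\varphi_{B(x)}\le2^j$. Partition $J$ into three sets:

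- $J_1$, where $B(x)$ has more than $D$ near pairs;
- $J_2$, the remaining points at which the round reduces $\varphi_{B(x)}$ by at least half;
- $J_3$, the rest.

For $x\in J_1$, parts (b) and (c) give more than $D$ vertices with $y$-values in $[x-\gamma-3\sigma,\,x+2\gamma]$. This interval has length at most $4\sigma$. Integrating over $x$ yields $|J_1|\le4\sigma n/D<\mu$.

For $x\in J_3$, all near pairs of $B(x)$ are revealed in the round. The arcs into $B(x)$ that remain unknown still carry more than $2^{j-2}$. Their tails have $y\le x-\sigma$, and their heads have $y\ge x-2\gamma$.

Suppose that $|J_3|\ge\mu$. Then some interval $I$ of length $\sigma$ has $|J_3\cap I|\ge\mu\sigma/2=11\kappa\gamma$. Choose $x_0\in J_3\cap I$ within $\gamma$ of the infimum of this set. The points of $J_3\cap I$ above $x_0+2\gamma$ have measure at least $8\kappa\gamma$, so they account for at least $4\kappa$ distinct groups. All the remaining unknown arcs into these groups enter $S_{x_0}$. Together they carry more than $\kappa2^j$, contradicting (4).

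Thus $|J_3|<\mu$, and so $|J_2|\ge\mu$. The lemma follows. ∎

A group can be counted in Lemma 4.3 only $O(\log n)$ times. Hence there are $O(s\gamma\log n/\mu)<R$ rounds, and failure does not occur. This proves Lemma 4.1.

### 4.3 Completing the Algorithm

Start with $\Delta=k$. Apply Lemma 4.1 repeatedly, halving $\Delta$ after each failure. The gap between the true and known maximum flows is always at most $2\Delta$, so there are $O(1)$ successes for each $\Delta$. After $O(\log n)$ applications, the gap is below the reciprocal of the common denominator, and is therefore zero.

Compute a known maximum flow. It remains to find the vertices reachable from $o$ in its true residual network. Grow a set $S$ from $o$, keeping it closed under known residual arcs. Process each $u\in S$ once, revealing those hidden pairs $(u,B)$ for which $B\not\subseteq S$.

Whenever a vertex is processed, $S$ is a cut of capacity at most $k$ in $H$. So at most $\kappa$ pairs are revealed per vertex, at a total cost of $O(\kappa n^2/s)$. At the end, no true residual arc leaves $S$, so $S$ is a minimum cut. This proves Theorem 3.1. ∎

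## 5 Densities Close to a Fixed Fraction

We now prove Theorem 3.2. To *push* from $u$ to $v$ is to send one unit along a $u$–$v$ path of positive residual capacity. Whichever path is used, this decreases $c^+(S)$ by $[u\in S]-[v\in S]$ for every $S$.

**Lemma 5.1.** *For a residual network on $O(n)$ vertices with polynomially bounded integer capacities, we can support the following operations:*

- *increase or decrease one capacity by 1;*
- *push from $u$ to a vertex reachable from $u$;*
- *list the vertices reachable from, or able to reach, a given vertex.*

*Whp, any polynomial number $T$ of adaptively chosen operations is handled correctly in total time $\tilde O((T+n^{0.695})n^{1.99})$. The capacities are stored explicitly. The structure may also send flow around cycles, which changes neither $c^+$ nor $c(u,v)+c(v,u)$.*

We prove the lemma in Section 5.2.

### 5.1 Random Pushes

**Update processing.** We maintain integer capacities $c$ on $V\cup\{t\}$ and a vector $b\in\mathbb Z_{\ge0}^V$ such that
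$$q\cdot\mathrm{ex}_{p/q}(S)=b(S)-c^+(S)\quad\text{for all }S\subseteq V.\tag{5}$$
We also require that $c(u,v)+c(v,u)=qw(uv)$ for $u,v\in V$, and that no vertex with $b(v)>0$ reaches $t$.

To initialize, orient the weights $qw$ integrally, and put $b(v)=(\ell(v)-p)_+$ and $c(v,t)=(\ell(v)-p)_-$. Then route as much of $b$ as possible to $t$.

To insert one unit of scaled weight on $uv$, increment $c(u,v)$ and $b(u)$. To delete one, decrement a positive direction, say $c(u,v)$, and increment $c(u,t)$. Both preserve (5). Afterwards, while some $v$ with $b(v)>0$ reaches $t$, push from $v$ to $t$ and decrement $b(v)$.

Applying (5) to the set reachable from the support of $b$ shows that
$$b(V)=q\max_S\mathrm{ex}_{p/q}(S)\le n|q\rho^*-p|.$$
An update changes the middle expression by at most $qN$. It therefore takes $O(qN)$ operations of Lemma 5.1.

**Query processing.** Put $d(v)=b(v)-(q\lambda-p)$. Then $\|d\|_1\le k$, and we want to maximize
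$$F(S)=q\cdot\mathrm{ex}_\lambda(S)=d(S)-c^+(S).$$
Whenever we push from $u$ to $v$, we also move one unit of $b$, and hence of $d$, from $u$ to $v$. We ignore the coordinate $t$. This leaves $F$ unchanged. During a query, $b$ may become negative.

The *relaxation* is a bipartite flow problem. A vertex with $d(u)>0$ is a source with supply $d(u)$. A vertex with $d(v)<0$ is a sink with capacity $-d(v)$, and $t$ is a sink with infinite capacity. Each source has an infinite-capacity arc to every sink that it reaches under $c$.

Since $|q\lambda-p|<1$, the support of $b$ contains all sources if $q\lambda\ge p$, and all sinks other than $t$ if $q\lambda<p$. Thus $\|b\|_1+1$ reachability queries construct the relaxation. Compute a maximum flow $\varphi$ and a minimum cut in it.

- If $q\lambda\ge p$, let $C$ be the set reachable from the sources on the source side of the cut.
- Otherwise, let $C$ be the set of vertices that reach no sink on the sink side.

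In both cases, $t\notin C$ and $c^+(C)=0$. Moreover, $C$ contains every source on the source side and no sink on the sink side. Therefore
$$F(C)\ge\sum_vd(v)_+-|\varphi|.\tag{6}$$

A *trial* has steps $i=0,\dots,2k^2-1$. In step $i$, solve the current relaxation; its value is at most $k+i$. Select at most one pair, choosing $(u,v)$ with probability $\varphi(u,v)/(k+i+1)$, and push from $u$ to $v$.

After the last step, solve the relaxation once more and record $C$. Then undo the pushes by pushing in the opposite directions, in reverse order. This is possible because $c^+$ determines reachability, and it restores all the invariants. Run $O(\log n)$ trials, and return the recorded set with the largest $F(C)$.

**Correctness.** Fix a maximizer $S^*$ of $F$. In any step, the sources in $S^*$ send their whole supply, except for at most $\sum_vd(v)_+-|\varphi|$. The sinks in $S^*$ receive at most their capacity. By (6),
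$$\sum_{u,v}\varphi(u,v)\big([u\in S^*]-[v\in S^*]\big)\ge d(S^*)-F(C)\ge d(S^*)-F(S^*)=c^+(S^*).$$
So step $i$ multiplies the expectation of $c^+(S^*)$ by at most $(k+i)/(k+i+1)$.

Initially $c^+(S^*)\le d(S^*)\le k$, since $F(S^*)\ge0$. At the end of a trial, the expectation is at most $k^2/(k+2k^2)<1/2$. As $c^+(S^*)$ is a nonnegative integer, it is zero with probability at least $1/2$.

In that event, no flow of the relaxation leaves $S^*$. The first inequality above then gives $F(C)\ge d(S^*)=F(S^*)$. Hence some trial finds a maximizer whp.

**Runtime.** Throughout a trial, $\|b\|_1=O(k^2)$. So a trial uses $O(k^4)$ operations of Lemma 5.1, together with $O(k^2)$ maximum flows on $O(nk^2)$ arcs each. This proves Theorem 3.2. ∎

### 5.2 Proof of Lemma 5.1

We combine three standard tools: counting walks modulo a prime [KS02], low-rank updates [San04, BS19], and random hitting sets [UY91]. The difficulty is that one push may change $n$ arcs.

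Set $K=n^{0.695}$, $r=n^{0.705}$ and $h=n^{0.01}$, rounded to integers. We restart after every $K$ operations, and show that these take $\tilde O(Kn^{1.99})$ time.

**The stored flow.** Write $c(u,v)=a(u,v)-f(u,v)+f(v,u)$, where $0\le f\le a$ and initially $f=0$. A push changes $f$ along a path. An increment increases $a(u,v)$. A decrement decreases $a(u,v)$ if $a(u,v)>f(u,v)$. Otherwise, it decreases both $a(v,u)$ and $f(v,u)$.

After each operation, we decompose $f$ into at most $K$ simple paths and discard the cycles. This costs $\tilde O(nK)$.

**Promotions.** We keep an ordered list of *promoted* vertices, initially empty. Let $U$ be the set of other vertices, placed after the list in a fixed order. Whenever $f$ visits more than $r$ vertices of $U$, we append all of those vertices to the list, path by path. We also add the vertex pairs used by $f$ to a set $E'$. There are $O(n/r)$ promotions, so $|E'|=O(n^2K/r)=O(n^{1.99})$.

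Call a set $S$ *locally closed* if no residual arc on a pair in $E'\cup\operatorname{supp}f$ leaves it. We claim that such a set meets the promoted list in $O(nK/r)$ intervals.

No flow of $f$ enters $S$, because the reverse residual arc would leave $S$. Thus at most $K$ units of $f$ leave $S$. Every arc on a pair of $E'$ that leaves $S$ has $a=f$. The total $a$-capacity of these arcs is therefore at most $K$ now, and was at most $2K$ at any earlier time. So the paths of any one promotion leave $S$ at most $2K$ times and enter it at most $3K$ times. This proves the claim.

**Counting walks.** Let $X\subseteq U$ consist of the vertices that lie on $f$ or are incident to a changed entry of $a$. Then $|X|\le r+2K$. Put $Y=U\setminus X$. All arcs incident to $Y$ have their initial capacities.

Let $A$ be the 0/1 adjacency matrix of the initial network. For a vertex set $Z$, let $I_Z$ be its diagonal indicator matrix, and define
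$$W_Z=\sum_{j=1}^hx^jA(I_ZA)^{j-1}.$$
This matrix counts short walks whose interior vertices lie in $Z$. We recompute $W_U$ at the start and after each promotion. The total cost is
$$\tilde O\big((n/r)\,hn^\omega\big)=\tilde O(n^{2.677})\le\tilde O(Kn^{1.99}).$$

Splitting a walk at its first interior vertex in $X$ gives, modulo $x^{h+1}$,
$$W_Y=W_U-W_Y[\cdot,X]\,W_U[X,\cdot],\qquad W_Y[\cdot,X]=W_U[\cdot,X]\,\big(I+W_U[X,X]\big)^{-1}.\tag{7}$$
The inverse exists because $W_U$ has no constant term. For each operation we compute $W_Y[\cdot,X]$, at cost $\tilde O(h^2nr^{\omega-1})=O(n^{1.99})$. We can compute any $r$ columns of $W_Y$ within the same bound.

Say that there is a *long arc* from $u$ to $v$ if some walk of length between 2 and $h$ joins them with its interior in $Y$. By (7), the matrix counting these walks has the form $M_0-LR$. Here $M_0$ is fixed between promotions, and $L$ and $R$ have inner dimension $O(hr)$. We store the row and column prefix sums of $M_0$ and $A$. We also store each vertex's current residual neighbors in search trees, sorted in the vertex order.

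**Searching.** To search from a source, sample a fresh random set of $\Theta((n/h)\log n)$ vertices. Let $Z$ consist of the sample, the promoted vertices, $X$, and the endpoints of the operation.

Run a 0/1 breadth-first search on $Z$, in which residual arcs cost 0 and long arcs cost 1. After each discovery, first follow the residual arcs on $E'\cup\operatorname{supp}f$ until the explored set is locally closed. By the claim, the explored and unexplored parts of $Z$ then each consist of $\tilde O(nK/r+r+n/h)=\tilde O(n^{0.99})$ intervals.

A residual arc from a given vertex to an unexplored vertex can be found with one tree search per interval.

For long arcs, maintain a segment tree containing the sums of the columns of $R$ over unexplored vertices. Its total cost is $\tilde O(nhr)$. Using this tree and the prefix sums, we can sum a row of $M_0-LR$ over the unexplored vertices of any range in $\tilde O(n^{0.99}+hr)$ time. The counts are nonnegative, so binary search finds a long arc or shows that none exists.

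Each attempt either discovers a vertex or exhausts one vertex for one kind of arc. There are therefore $O(n)$ attempts, and the search takes $\tilde O(n^{1.99})$ time.

For each reachable target, fix a path from the source with the fewest vertices in $Y$. Whp, every $h-1$ consecutive vertices on these paths include a sampled vertex. So the search finds all reachable vertices of $Z$. It reaches each one using no more long arcs than the number of $Y$-vertices on the fixed path.

A vertex outside $Z$ is reachable exactly when its column of $A+M_0-LR$ has a positive sum over the explored rows. All these sums take $\tilde O(n^{1.99})$ time. Searching backwards is symmetric, since the complement of the explored set is then locally closed.

**Pushing.** Search from $u$. If the path found to $v$ has at most $r$ long arcs, compute the columns of $W_Y$ at their heads. Expand each long arc one vertex at a time, always choosing an out-neighbor in $Y$ with a nonzero count for the remaining length. This costs $O(rhn)$. Remove cycles from the resulting walk and push along it.

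Otherwise, every residual $u$–$v$ path has more than $r$ vertices in $Y$. Find a path by ordinary search in $O(n^2)$ time, and push along it. Even after cycles are discarded, the difference between the new and old flows contains a residual $u$–$v$ path. The old flow avoids $Y$, so the new flow visits more than $r$ vertices of $U$. A promotion follows, and it pays for the search.

**Arithmetic.** All counts are computed modulo a random prime of $\Theta(\log n)$ bits. Each tested integer has $O(h\log n)$ bits, so a nonzero one remains nonzero whp. Until the first such error, the execution agrees with the execution over the integers, which does not depend on the prime. A union bound therefore applies even to adaptively chosen operations. ∎

## 6 Conclusions

An exact densest subgraph can be maintained in truly subquadratic update time. The main remaining question is quantitative: can the exact problem be solved as fast as dynamic reachability? It would also be interesting to obtain worst-case bounds, to allow arbitrary polynomial weights, and to extend the result to the hypergraphs of [BBCG22].
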